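\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}\def\St{\mathbb S^2}
\def\P{\mathbb P}\def\B{\mathbb B}\def\cE{\mathcal E}\def\cM{\mathcal M}
\def\cT{\mathcal T}\def\cC{\mathcal C}\def\eps{\varepsilon}
\DeclareMathOperator{\grad}{grad}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}

\title[Thermal activation through bubbling in 2D SLLG]{Thermal Activation through Bubbling in 2D Stochastic Landau-Lifshitz-Gilbert Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

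\begin{document}

\begin{abstract}
We study the stochastic Landau-Lifshitz-Gilbert equation on the 2D torus with space-time white thermal noise, discretised with mesh $1/N$, as $N\to\infty$ and the temperature $\theta$ tends to zero. For $\theta\log^2N\to0$ we prove the N\'eel-Brown law for transition times, including transitions that change the topological degree. The barrier is a mountain pass level of the continuum energy in the $L^2$ topology. It is approached by continuous deformations and by creating or removing harmonic spheres of degree $\pm1$, one at a time. In a chiral magnet, nucleation takes time $e^{(4\pi+o(1))/\theta}$, and the lowest skyrmion accessible at that energy, $m_*$, lives for time $e^{(4\pi-\cE(m_*)+o(1))/\theta}$. The lower bounds on the times need only $\theta\log N\to0$. Under this condition we also prove large deviations for the Gibbs measure in all topological sectors, for which the condition is optimal.
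\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In two space dimensions the Landau-Lifshitz-Gilbert equation (LLG)
\[
\partial_tm=-m\times(\Delta m+\alpha\,m\times\Delta m),\qquad |m|=1,\quad\alpha>0,
\]
is critical for the Dirichlet energy $E(m)=\frac12\int|\nabla m|^2$. A solution may concentrate a harmonic sphere at a point and so change its degree. Struwe's theory \cite{Struwe}, carried over to LLG in \cite{Harpes}, continues the flow by discarding the bubble, and the energy drops by at least $4\pi$. For the heat flow one also knows weak solutions in which a bubble emerges from a point and the energy jumps up \cite{BDH,Topping}. The deterministic theory excludes this reverse bubbling in order to obtain uniqueness.

In a magnetic film at positive temperature both events occur: skyrmions collapse, and they nucleate. Goldys, Jiao and Melcher \cite{GJM} name these processes as the motivation for their stochastic version of Struwe's theory; see \cite{Hocquet1,Hocquet2} for the harmonic map flow. For spatially regular noise they construct unique pathwise solutions of the stochastic equation (SLLG), and show that each singular point carries energy at least $4\pi$. How often singular events happen is left open. Moreover, thermal noise is not regular. The fluctuation-dissipation relation makes it white in space and time \cite{Brown}, and in two dimensions such noise acts on all scales at once.

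The expected answer is the N\'eel-Brown law: at a small temperature $\theta$, a transition takes time $\exp(\text{barrier}/\theta)$. For a fixed number of spins this follows from Freidlin-Wentzell theory \cite{FW,KRV,BBNP}. For the SLLG in one dimension with coloured noise, see \cite{BGJ,BGL}. In two dimensions, sharp results exist for the subcritical Allen-Cahn equation \cite{BDW}, and lattice spin dynamics has been compared with the harmonic map flow at polynomially small temperatures \cite{GKMMN}. For a skyrmion there is no continuous path to the uniform state, so the classical barrier is infinite. Computations \cite{HRM,PLJU} and a formal reduction to finitely many modes \cite{BMS} predict that the role of the saddle is played by the Belavin-Polyakov energy $4\pi$ \cite{BP}. We know of no proof of this prediction.

In this work we prove the N\'eel-Brown law in the continuum limit, for general transitions and with any amount of bubbling. The main difficulty is that the energy of a typical configuration with $N^2$ spins is of order $\theta N^2$. This diverges in most of our range, while the barrier has to be found up to $o(1)$.

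As in \cite{GJM}, our approach rests on fields of rotations, which turn the exchange energy into a gauged one. We use them to carry the thermal fluctuations along a macroscopic path, and we control the gauge terms by reflection positivity. A change of degree forces the rotations to have a vortex, whose position and axis we adapt to the configuration. On the geometric side, we show that any concentration of energy can be removed from the lattice without raising the energy. The reason is that the energy is a harmonic function on the hyperbolic space of conformal deformations of the target.

\subsection{Thermal noise}
Let $\T^2=\R^2/\Z^2$. We write $\|\cdot\|$ and $\B_\delta(m)$ for the norm and the closed balls of $L^2(\T^2;\R^3)$. Unless $H^1$ is mentioned, \emph{all topological notions refer to this norm}. On $X=H^1(\T^2;\St)$ consider
\[
\cE(m)=E(m)+D(m)+V(m),\qquad D(m)=\sum_{i=1}^2\int_{\T^2}A_i\cdot(m\times\partial_im)\,dx,
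\]
and put $\cE=\infty$ outside $X$. The vectors $A_i\in\R^3$ describe the Dzyaloshinskii-Moriya interaction. The functional $V$ is smooth on $L^2(\T^2;\R^3)$ and Lipschitz on bounded sets, which covers applied fields, uniaxial anisotropy and stray fields. Integration by parts gives
\begin{equation}\label{Dcont}
|D(m)-D(m')|\le C\|m-m'\|\,(\|\nabla m\|+\|\nabla m'\|).
\end{equation}
Hence the sets $X_c=\{\cE\le c\}$ are compact.

Let $N\ge4$ be even, $\eps=1/N$, $\Lambda=(\eps\Z/\Z)^2$ and $\cM=(\St)^\Lambda$, with uniform measure $\sigma$. Lattice fields are extended to be constant on the squares centred at the sites. Bonds are pairs $b=(x,y)$ with $y=x+\eps e_i$, and we put $A_b=A_i$ and $\nabla_bu=(u_y-u_x)/\eps$. Both site and bond fields carry the inner product $\langle f,g\rangle=\eps^2\sum f\cdot g$. For a bond field $a$ let
\[
J_a(u)=\eps\sum_ba_b\cdot(u_x\times u_y).
\]
The lattice energy is $\cE_N=E_N+J_A+V$, where $E_N(u)=\frac12\|\nabla u\|^2$. With $H=-\grad\cE_N(u)$, the SLLG reads
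\begin{equation}\label{sllg}
du=-u\times(H+\alpha\,u\times H)\,dt+\sqrt{2\alpha\theta}\;u\times\circ\,dW.
\end{equation}
Here the $\eps W_x$ are independent Brownian motions in $\R^3$, so that $\dot W$ is discretised space-time white noise. The Gibbs measure $\pi_N\propto e^{-\cE_N/\theta}\sigma$ is invariant. The precession preserves $\sigma$ and $\cE_N$, so the generator $L$ satisfies
\begin{equation}\label{dirichlet}
-\int fLf\,d\pi_N=\alpha\theta\int\|\grad f\|^2\,d\pi_N.
\end{equation}
The temperature $\theta=\theta_N>0$ always satisfies
\begin{equation}\tag{H1}\label{H1}
\theta\log N\to0.
\end{equation}
Where stated, we also assume
\begin{equation}\tag{H2}\label{H2}
\theta\log^2N\to0.
\end{equation}
Some restriction is unavoidable, since at fixed temperature the Heisenberg model has exponentially decaying correlations \cite{OpenAI,DHY}.

\subsection{Main results}
Let $S\subset X$ be nonempty and closed in $L^2$. For $m\in X$ define
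\[
\Gamma(m,S)=\inf\{c\ge\cE(m):\text{ the connected component of $m$ in $X_c$ meets }S\}.
\]
Since we use the $L^2$ topology, a connected subset of $X_c$ may contain maps of different degrees. For a solution of \eqref{sllg} let
\[
\tau_r(S)=\inf\{t\ge0:\dist(u(t),S)\le r\}.
\]

\begin{definition}\label{def:loceq}
Laws $\mu_N$ on $\cM$ are in \emph{local equilibrium at $m_*\in X$} if $\|u-m_*\|\to0$ in $\mu_N$-probability and
\[
\frac{d\mu_N}{d\pi_N}\le\exp\frac{\cE(m_*)-\min\cE+o(1)}\theta .
\]
\end{definition}

By Theorem \ref{thm:ldp} below, $\pi_N$ conditioned on a slowly shrinking ball around $m_*$ is an example. If $m_*$ is the unique ground state, $\pi_N$ itself is an example.

\begin{theorem}[N\'eel-Brown law]\label{thm:main}
Let $m_*\in X$ be smooth, with $\Gamma:=\Gamma(m_*,S)>\cE(m_*)$, and start \eqref{sllg} in local equilibrium at $m_*$. For every $\delta>0$ and all sufficiently small $r>0$ the following holds as $N\to\infty$.
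\begin{enumerate}
\item[(a)] $\P\big(\theta\log\tau_r(S)\ge\Gamma-\cE(m_*)-\delta\big)\to1$.
\item[(b)] Suppose that $S$ contains all maps of energy less than $\cE(m_*)$, and that either \eqref{H2} holds or $\Gamma<\min\cE+4\pi$. Then
\[
\P\big(\theta\log\tau_r(S)\le\Gamma-\cE(m_*)+\delta\big)\to1.
\]
\end{enumerate}
\end{theorem}

The assumption on $S$ in (b) is the usual one: it prevents the process from being trapped in a deeper well on its way.

We next describe $\Gamma$ in terms of bubbles. Identify $\R^2$ with $\mathbb C$, and let $\Sigma(\zeta)=(2\zeta,1-|\zeta|^2)/(1+|\zeta|^2)$ be the inverse stereographic projection. Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

\begin{definition}\label{def:moves}
A \emph{deformation} is an $H^1$-continuous path in $X$. Its \emph{cost} is the maximum of $\cE$ along it.

Let $O\in O(3)$ and $0<\rho<\frac14$, and let $m\in X$ equal $Oe_3$ near the closed disc $\overline{B_\rho(x_0)}$. Put $m^0=m$. For $\lambda>0$, let $m^\lambda=m$ outside the disc and
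\[
m^\lambda(x_0+z)=O\,\Sigma\big(\lambda\chi(|z|/\rho)/z\big),\qquad|z|<\rho.
\]
The path $(m^\lambda)_{0\le\lambda\le\lambda_0}$, run in either direction, is a \emph{bubble move}. Its cost is $\sup_\lambda\cE(m^\lambda)$.

A \emph{chain} is a finite concatenation of deformations and bubble moves, and its cost is the largest of their costs. It is \emph{smooth} if the deformations are smooth homotopies and the backgrounds $m$ are smooth.
\end{definition}

A bubble move changes the degree by $\pm1$. As $\lambda\downarrow0$ we have $E(m^\lambda)=E(m)+4\pi+O(\lambda^2)$ and $\cE(m^\lambda)\to\cE(m)+4\pi$. So it costs at least $\cE(m)+4\pi$.

\begin{theorem}\label{thm:chain}
$\Gamma(m,S)$ is the infimum of the costs of chains from $m$ to $S$. In particular, if $\Gamma(m,S)<\min\cE+4\pi$, it is the classical mountain pass level over $H^1$-continuous paths.
\end{theorem}

Our principal example is the chiral magnet
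\begin{equation}\label{chiral}
\cE(m)=\int_{\T^2}\tfrac12|\nabla m|^2+\kappa\,m\cdot\curl m+h(1-m^3)\,dx,\qquad h>\kappa^2>0.
\end{equation}
Its unique ground state is $e_3$, with energy zero.

\begin{theorem}[Nucleation and lifetime of skyrmions]\label{thm:sky}
For \eqref{chiral}, let $\cC$ be the component of $e_3$ in $X_{4\pi}$. Among the maps of nonzero degree in $\cC$ there is one of least energy, $m_*$. It is a smooth local minimiser of degree $\pm1$, and $0<\cE(m_*)<4\pi$. Assume \eqref{H2}, and put
\[
S_0=X_{\cE(m_*)}\cap\{\deg=0\},\qquad S_1=X_{\cE(m_*)}\cap\{\deg\ne0\}.
\]
For $\delta>0$ and all sufficiently small $r>0$, with probability tending to one,
\begin{enumerate}
\item[(a)] $|\theta\log\tau_r(S_1)-4\pi|\le\delta$, if $u(0)$ has law $\pi_N$;
\item[(b)] $|\theta\log\tau_r(S_0)-(4\pi-\cE(m_*))|\le\delta$, if $u(0)$ is in local equilibrium at $m_*$.
\end{enumerate}
\end{theorem}

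Finally, we have the following result at equilibrium.

\begin{theorem}\label{thm:ldp}
Under \eqref{H1}, the measures $\pi_N$ satisfy a large deviation principle in $L^2(\T^2;\R^3)$ with speed $1/\theta$ and good rate function $\cE-\min\cE$.
\end{theorem}

Here \eqref{H1} is optimal. If $\cE=E$ and $\liminf\theta\log N>0$, the McBryan-Spencer bound \cite{MS} prevents concentration near the constant maps.

Section \ref{sec:trans} contains the estimates for rotation fields. Theorem \ref{thm:chain} is proved in Section \ref{sec:remove}. In Section \ref{sec:pass} we carry sets of configurations along chains. Theorem \ref{thm:ldp} is proved in Section \ref{sec:ldp}, and Theorems \ref{thm:main} and \ref{thm:sky} in Section \ref{sec:NB}. Section \ref{sec:end} discusses what remains open.

\section{Transformation}\label{sec:trans}

Constants $c,C$ do not depend on $N$. We identify a smooth map with its restriction to $\Lambda$; this changes its energy and its $L^2$ distances by $O(\eps)$. By \eqref{H1}, powers of $N$ and of $\theta$ are $e^{o(1/\theta)}$. The nonzero eigenvalues of the lattice Laplacian $-\Delta$ satisfy $\omega_k\asymp|k|^2$ and $\sum\omega_k^{-1}\le C\log N$.

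\subsection{Gaussian domination}
Let $Z_N=\int e^{-E_N/\theta}d\sigma$, and put
\[
\pi^0=Z_N^{-1}e^{-E_N/\theta}\sigma,\qquad\nu=Z_N^{-1}e^{-\cE_N/\theta}\sigma .
\]
Thus $\pi_N=\nu/\nu(\cM)$. The next lemma combines the Gaussian domination of \cite{FSS} with a diamagnetic inequality, cf.\ \cite{BFS}. We include the standard argument.

\begin{lemma}\label{lem:GD}
For all $Q_b\in O(3)$ and $f_b\in\R^3$,
\[
\int\exp\Big(-\frac1{2\theta}\sum_b|u_y-Q_bu_x-f_b|^2\Big)d\sigma\le Z_N .
\]
\end{lemma}

\begin{proof}
Write $Z(\phi)$ for the integral, where $\phi_b$ is the Euclidean motion $p\mapsto Q_bp+f_b$. Reversing a bond replaces $\phi_b$ by its inverse. Cut the torus into two halves that are exchanged by a reflection through midpoints of bonds. The kernel $e^{-|p-q|^2/2\theta}$ is positive definite, and $|\phi_bp-\phi_bq|=|p-q|$. So the Cauchy-Schwarz inequality gives $Z(\phi)^2\le Z(\phi^+)Z(\phi^-)$. Here $\phi^\pm$ agrees with $\phi$ on one half, is its mirror image on the other, and is the identity on the cut bonds.

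Since $Z(\phi)\to0$ as $|f|\to\infty$, maximisers exist. Choose one with the fewest nontrivial bonds. If it has a nontrivial bond, cut through it. Both $\phi^\pm$ are then maximisers, and one of them has fewer nontrivial bonds, a contradiction.
\end{proof}

Put $\nabla^Q_bu=(u_y-Q_bu_x)/\eps$ and $\pi^Q=Z_N^{-1}e^{-\|\nabla^Qu\|^2/2\theta}\sigma$. The lemma says that, for every bond field $f$,
\begin{equation}\label{subG}
\int e^{\langle f,\nabla^Qu\rangle/\theta}\,d\pi^Q\le e^{\|f\|^2/2\theta}.
\end{equation}

\begin{corollary}\label{cor:GD}
{\rm(a)} Let $\cT$ be a linear map from bond fields to a Euclidean space, with $\|\cT\|^2\le t$. Then
\[
\theta\log\pi^Q\big(\|\cT\nabla^Qu\|^2\ge\eta\big)\le-\frac{\eta-2\theta\|\cT\|_{\rm HS}^2}{4t}.
\]
{\rm(b)} Let $m:\Lambda\to\R^3$ and $\xi=u-m$. For a bond field $a$ put $q_a(\xi)=\eps^2\sum_b|a_b|^2|\xi_x||\xi_y|$. Then
\[
\pi^0\big(|J_a(\xi)|\ge\eta,\ q_a(\xi)\le\delta^2\big)\le2\exp\frac1\theta\Big(E_N(m)-\frac{\eta^2}{8\delta^2}\Big).
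\]
{\rm(c)} $\nu(B)\le e^{C/\theta}\pi^0(B)^{1/2}$ for all Borel sets $B$.
\end{corollary}

\begin{proof}
(a) For a standard Gaussian vector $\gamma$ we have $e^{\|z\|^2/4t\theta}=\mathbb E\,e^{\langle\gamma,z\rangle/\sqrt{2t\theta}}$. Let $s_i$ be the singular values of $\cT$. By \eqref{subG},
\[
\int e^{\|\cT\nabla^Qu\|^2/4t\theta}d\pi^Q\le\mathbb E\,e^{\|\cT^*\gamma\|^2/4t}=\prod_i\Big(1-\frac{s_i^2}{2t}\Big)^{-1/2}\le e^{\|\cT\|_{\rm HS}^2/2t}.
\]
Now use Markov's inequality.

(b) If $\eps|a_b|\le1$, let $Q_b$ be the rotation about $a_b$ by the angle $\arcsin(\eps|a_b|)$. Otherwise let $Q_b=I$. In both cases
\[
\xi_y\cdot(Q_b-I)\xi_x\ge\eps\,a_b\cdot(\xi_x\times\xi_y)-\eps^2|a_b|^2|\xi_x||\xi_y|.
\]
Apply Lemma \ref{lem:GD} with $f_b=m_y-Q_bm_x$, so that $u_y-Q_bu_x-f_b=\xi_y-Q_b\xi_x$. With $Y=E_N(u)-E_N(\xi)=\langle\nabla m,\nabla u\rangle-E_N(m)$, we obtain
\[
\int e^{(Y+J_a(\xi)-q_a(\xi))/\theta}d\pi^0\le1 .
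\]
By \eqref{subG}, $\int e^{-Y/\theta}d\pi^0\le e^{2E_N(m)/\theta}$. The Cauchy-Schwarz inequality yields
\begin{equation}\label{Jexp}
\int e^{(J_a(\xi)-q_a(\xi))/2\theta}d\pi^0\le e^{E_N(m)/\theta}.
\end{equation}
Replace $a$ by $\pm\eta a/(2\delta^2)$ and use Markov's inequality.

(c) Use \eqref{Jexp} with $m=0$ and $a=-4A$, the boundedness of $V$ on $\cM$, and the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Upper bound at equilibrium}
Summation by parts gives, for all lattice fields,
\begin{equation}\label{Jbil}
|J_A(m+\xi)-J_A(m)-J_A(\xi)|\le C\|\xi\|\|\nabla m\|,\qquad|J_A(\xi)|\le C\|\xi\|\|\nabla\xi\|.
\end{equation}
Let $m\in X$ and $\eta>0$. Approximate $m$ in $H^1$ by smooth maps \cite{SU}, and apply \eqref{Jbil} and Corollary \ref{cor:GD}(b). This gives
\begin{equation}\label{replace}
\lim_{\delta\to0}\limsup_N\theta\log\pi^0\big(u\in\B_\delta(m),\ |J_A(u)-D(m)|>\eta\big)=-\infty .
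\end{equation}

\begin{proposition}\label{prop:upper}
For closed $F\subset L^2(\T^2;\R^3)$, $\limsup_N\theta\log\nu(F)\le-\inf_F\cE$.
\end{proposition}

\begin{proof}
The part of $u$ with frequencies $|k|>K$ has the form $\cT\nabla u$, with $\|\cT\|^2\le CK^{-2}$ and $\|\cT\|^2_{\rm HS}\le C\log N$. By Corollary \ref{cor:GD}(a),(c), for all $M,\eta>0$ there are finitely many balls of radius $\eta$ whose complement has $\nu$-measure at most $e^{-M/\theta}$ for large $N$. This implies exponential tightness \cite[Ch.~3]{FK}. It remains to estimate small balls around a map $m$, which we may assume to be $\St$-valued.

If $c<E(m)\le\infty$, choose a smooth $f$ with $-\int m\cdot\operatorname{div}f-\frac12\|f\|^2>c$. By \eqref{subG}, $\pi^0(\B_\delta(m))\le e^{-c/\theta}$ for small $\delta$ and large $N$. The bound for $\nu$ follows from Corollary \ref{cor:GD}(c), together with \eqref{replace} and the continuity of $V$ when $m\in X$.
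\end{proof}

\subsection{Rotation fields}
A field $R:\Lambda\to SO(3)$ acts on $\cM$ site by site and preserves $\sigma$. Under the following conditions, it changes the energy of a thermal configuration by the same amount as that of its profile.

\begin{lemma}\label{lem:rot}
Let $w:\Lambda\to[1,\infty)$ satisfy $w_y\le Kw_x$ for all neighbours $x,y$. Let $m_0\in\cM$, and let $R_s$, $0\le s\le1$, be rotation fields with $R_0=I$. Put $m_s=R_sm_0$, and suppose that
\begin{equation}\label{rothyp}
|R_s(y)-R_s(x)|\le K\eps w_x,\quad|\partial_sR_s|\le KN,\quad\|\nabla m_s\|+\|w^{-1}\Delta m_s\|\le K .
\end{equation}
For $M,\eta>0$ there are $\delta>0$ and $N_0$, depending on $(w,m_0,R)$ only through $K$, such that for $N\ge N_0$ the set of $u$ with
\[
\|w(u-m_0)\|\le\delta,\qquad\sup_s\big|\cE_N(R_su)-\cE_N(u)-\cE_N(m_s)+\cE_N(m_0)\big|>\eta
\]
has $\nu$-measure at most $e^{-M/\theta}$.
\end{lemma}

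\begin{proof}
Let $\xi=u-m_0$, so that $R_su=m_s+R_s\xi$, and suppose $\|w\xi\|\le\delta\le1$. We have $E_N(m+\zeta)=E_N(m)-\langle\Delta m,\zeta\rangle+E_N(\zeta)$. By \eqref{Jbil} and \eqref{rothyp}, the expression inside the absolute value therefore equals
\[
E_N(R_s\xi)-E_N(\xi)+J_A(R_s\xi)-J_A(\xi)+O(\delta).
\]
With $Q_b=R_s(y)^TR_s(x)$,
\[
E_N(R_s\xi)-E_N(\xi)=\sum_b\xi_y\cdot(I-Q_b)\xi_x .
\]
The symmetric part of $I-Q_b$ is $\frac12(I-Q_b)^T(I-Q_b)=O(\eps^2w_x^2)$, and contributes $O(\delta^2)$. The antisymmetric part contributes $J_a(\xi)$ with $|a_b|\le Cw_x$. Similarly, $J_A(R_s\xi)=J_{R_s^TA}(\xi)+O(\delta^2)$.

Altogether the expression is $J_{a_s}(\xi)+O(\delta)$, where $a_s$ does not depend on $u$ and $q_{a_s}(\xi)\le C\delta^2$. It is Lipschitz in $s$ with constant $CN^3$, so it suffices to consider $N^4+1$ values of $s$. Corollary \ref{cor:GD}(b),(c) and a union bound finish the proof.
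\end{proof}

\section{Removal of bubbles}\label{sec:remove}

This section is deterministic. Let $\phi_\delta$ be a standard mollifier supported in $B_\delta$, and put $v_\delta=\phi_\delta*v/|\phi_\delta*v|$ for $v\in X$. We recall the observation of Schoen and Uhlenbeck \cite{SU}. If $\eps_0$ is small and
\begin{equation}\label{small}
\sup_x\int_{B_\delta(x)}|\nabla v|^2\le\eps_0,
\end{equation}
then Poincar\'e's inequality gives $|\phi_{\delta'}*v|\ge1-C\sqrt{\eps_0}$ for $\delta'\le\delta$. Hence $(v_{\delta'})_{0\le\delta'\le\delta}$ is a deformation starting at $v$, and
\begin{equation}\label{moll}
E(v_{\delta'})\le(1+C\sqrt{\eps_0})E(v),\qquad\|v_{\delta'}-v\|\le C\delta\|\nabla v\|.
\end{equation}

\begin{lemma}\label{lem:smooth}
A chain between smooth maps can be replaced by a smooth chain, with an arbitrarily small increase of cost.
\end{lemma}

\begin{proof}
Replace the background $m$ of each bubble move by $m_\delta$, which is still constant near the disc if $\delta$ is small. Join the old and new endpoints by mollifying the background. It remains to treat a deformation $(m_s)$ between smooth maps. Its image is compact in $H^1$, so $(m_s)_\delta\to m_s$ in $H^1$ uniformly in $s$. Join $(m_0)_\delta$ to $m_0$ and $(m_1)_\delta$ to $m_1$ by mollification. The resulting path is continuous in $C^2$, and can be approximated by a smooth homotopy with the same endpoints.
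\end{proof}

\subsection{Maps supported in a disc}
The following lemma is the geometric core of the paper. Averaging over the conformal group of the target goes back, in infinitesimal form, to \cite{LS}.

\begin{lemma}\label{lem:disc}
Let $v\in X$ equal a constant $e$ near the boundary of a disc $B$, and let $\eta>0$. There is a chain that changes only the values in $B$ and ends with the constant $e$ in $B$, along which the Dirichlet energy in $B$ never exceeds its initial value by more than $\eta$.
\end{lemma}

\begin{proof}
In this proof $E$ denotes the energy in $B$, and we allow a fixed multiple of $\eta$ as error. We may assume that $e=e_3$ and, after mollifying inside $B$, that $v$ is smooth there. Write $v=\Sigma(1/\psi)$ with $\psi:B\to\mathbb C\cup\{\infty\}$.

\emph{Step 1: conformal deformation.} For $c\in\mathbb C$ and $t>0$ put $v_{c,t}=\Sigma(t/(\psi-c))$. These maps equal $e_3$ near $\partial B$, and $v_{0,1}=v$. We have
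\[
\Psi(c,t):=E(v_{c,t})=\frac12\int_B\Big(\frac{t(1+|\psi|^2)}{t^2+|\psi-c|^2}\Big)^2|\nabla v|^2\,dx .
\]
The weight is the Poisson kernel of the hyperbolic half-space $\mathbb H^3=\{(c,t)\}$; it equals $t^2$ where $\psi=\infty$. Hence $\Psi$ is a nonnegative harmonic function on $\mathbb H^3$.

Along hyperbolic Brownian motion started at $(0,1)$, $\Psi$ is a nonnegative local martingale. It therefore stays below $E(v)+\eta$ for all time with probability at least $\eta/(E(v)+\eta)>0$. The motion converges to a boundary point $(c_\infty,0)$ whose law has a density. By Sard's theorem, we can choose a path along which $\Psi\le E(v)+\eta$ and for which $c_\infty$ is a regular value of $\psi$.

Let $x_1,\dots,x_n$ be the preimages of $c_\infty$; possibly $n=0$. Put $L_j=d\psi(x_j)$ and $K(L)=|L|^2/(2|\det L|)\ge1$. We claim that
\begin{equation}\label{limit}
\Psi(c,t)\to4\pi\sum_jK(L_j)\qquad\text{as }(c,t)\to(c_\infty,0).
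\end{equation}
Indeed, away from the $x_j$ the maps $v_{c,t}$ converge to $e_3$ in $C^1$. Near $x_j$, substitute $y=\psi(x)$. The energy becomes the integral of $K(d\psi)$ against $4t^2(t^2+|y-c|^2)^{-2}dy$, an approximate identity of mass $4\pi$.

In particular $4\pi\sum K(L_j)\le E(v)+\eta$. Follow the Brownian path for a long time and then a straight segment. This deforms $v$ to $v_{c_\infty,t}$, for any sufficiently small $t$, with energy at most $E(v)+2\eta$.

\emph{Step 2: standard form.} Put $\psi_0=\psi-c_\infty$. We deform $\psi_0$ in three stages, keeping the value $\infty$ near $\partial B$ and creating no new zeros.
\begin{enumerate}
\item[(i)] In a small disc around each $x_j$, interpolate with a cut-off between $\psi_0$ and $L_j(x-x_j)$. The map becomes linear near $x_j$, and its differential at $x_j$ is unchanged.
\item[(ii)] Interpolate linearly between the reciprocal of the resulting map and
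\[
\sum_j\frac{\chi(|x-x_j|/\rho)}{L_j(x-x_j)},
\]
where $\rho$ is small. These two functions agree near the $x_j$ and are finite elsewhere.
\item[(iii)] Write $L_j=\ell_jH_j$ with $\ell_j$ orthogonal and $H_j$ positive definite. Replace $L_j$ by $\ell_jH_j^{1-s}$, $0\le s\le1$. This does not increase $K$.
\end{enumerate}
We obtain a compact, piecewise smooth family $\psi_s$ whose only zeros are the nondegenerate zeros $x_j$, with $K(d\psi_s(x_j))\le K(L_j)$. The proof of \eqref{limit} is uniform over this family. So, for small $t$, the deformation $\Sigma(t/\psi_s)$ has energy at most $E(v)+2\eta$.

It ends with $n$ disjoint bubbles as in Definition \ref{def:moves}, with $\lambda=t$. Remove them one after another by bubble moves. During these moves the energy is at most $4\pi n+O(t^2)$, and $4\pi n\le E(v)+\eta$.
\end{proof}

\subsection{Weakly convergent sequences}

\begin{proposition}\label{prop:local}
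Let $m_n\in X_c$ converge to $m$, and let $\eta>0$. For all large $n$, a chain of cost at most $c+\eta$ joins $m_n$ to $m$.
\end{proposition}

\begin{proof}
It is enough to prove this along a subsequence of any given subsequence. By \eqref{Dcont} and the continuity of $V$, it suffices to find, for any $\eta>0$, chains that stay in $\B_\eta(m)$ and satisfy $E\le E(m_n)+\eta$. After a short mollification, we may assume that $m_n$ is smooth. We may also assume that $|\nabla m_n|^2dx$ converges weakly to a measure $\varpi$.

Choose $\eps_0$ so small that the increase of energy in \eqref{moll} is much less than $\eta$. Let $x_1,\dots,x_p$ be the atoms of $\varpi$ of mass at least $\eps_0/4$, and let $\varpi'$ be $\varpi$ with these atoms removed. Choose $\delta\ll\eta$ such that $\varpi'(\overline{B_{2\delta}(x)})\le\eps_0/2$ for all $x$. Next choose $\eps_1$ small. Finally choose $r$ small, so that the discs $\overline{B_{2r}(x_j)}$ are disjoint and have $\varpi'$-mass less than $\eps_1$.

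For large $n$, there is a circle around $x_j$, of radius in $(r,2r)$, on which $\int_0^{2\pi}|\partial_\varphi m_n|^2d\varphi\le C\eps_1$. Rescale the enclosed disc to the unit disc. The boundary values have oscillation at most $C\sqrt{\eps_1}$. Interpolating radially to one of these values and normalising, we obtain a Lipschitz extension $g$ that is constant on $B_{1/2}$ and has energy at most $C\eps_1$. As $s$ decreases from $1$ to $1/16$, consider the deformation
\[
v_s(x)=\begin{cases}m_n(x/s),&|x|\le s,\\ g(sx/|x|^2),&s\le|x|\le\sqrt s,\\ g(x),&\sqrt s\le|x|\le1.\end{cases}
\]
By conformal invariance, it raises the energy by at most $2E(g)$. Its final map is constant for $\frac18\le|x|\le\frac12$, and Lemma \ref{lem:disc} joins it to $g$.

Doing this for each $j$, we reach a map $m_n'$ with $\|m_n'-m\|\le C\sqrt p\,r+o(1)$. The same distance bound holds along the way. The energy exceeds $E(m_n)$ by at most $Cp\eps_1$, plus the arbitrarily small error from Lemma \ref{lem:disc}.

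If $\eps_1$ is small and $n$ is large, both $m_n'$ and $m$ satisfy \eqref{small}. So they deform to $(m'_n)_\delta$ and $m_\delta$ with the bounds \eqref{moll}. Since $r$ was chosen after $\delta$, these two maps can be made arbitrarily close in $C^1$. Normalised linear interpolation joins them. As $E(m)\le\liminf E(m_n)$, the resulting chain has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
A chain of cost $c$ is a continuous path in $X_c$. Conversely, being joined by a chain of cost at most $c+\eta$ is an equivalence relation on $X_c$. By Proposition \ref{prop:local}, its classes are relatively open, so each component of $X_c$ lies in one class. Finally, a chain of cost less than $\min\cE+4\pi$ contains no bubble move.
\end{proof}

By Hopf's theorem, any two maps in $X$ are joined by some chain. Hence $\Gamma<\infty$.

\section{Passage through a singularity}\label{sec:pass}

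\subsection{The bubble on the lattice}
A shrinking bubble could meet an additional barrier when its size reaches the mesh. This does not happen if it is centred in a plaquette.

\begin{lemma}\label{lem:BP}
For every $\lambda\ge0$, the configuration $u_z=\Sigma(\lambda/z)$ on $(\Z+\frac12)^2$ satisfies $\frac12\sum_b|u_y-u_x|^2\le4\pi$.
\end{lemma}

\begin{proof}
Let $\lambda>0$. For neighbours $z,z'$,
\[
|u_z-u_{z'}|^2=\frac{4\lambda^2}{(\lambda^2+|z|^2)(\lambda^2+|z'|^2)}.
\]
Fix a row $q\in\Z+\frac12$, and put $a^2=\lambda^2+q^2$. We have
\[
\frac{4a^2+1}{(a^2+p^2)(a^2+(p+1)^2)}=\frac{1-2p}{a^2+p^2}+\frac{1+2(p+1)}{a^2+(p+1)^2}.
\]
Summing over $p\in\Z+\frac12$ gives $2\sum_p(a^2+p^2)^{-1}=2\pi a^{-1}\tanh\pi a$. By the symmetry between rows and columns, the energy is therefore at most
\[
4\lambda^2\sum_q\frac{2\pi}{a(4a^2+1)}\le2\pi\lambda^2\sum_q(\lambda^2+q^2)^{-3/2}.
\]
Poisson summation gives $\sum_qe^{-tq^2}=\sqrt{\pi/t}\sum_{k\in\Z}(-1)^ke^{-\pi^2k^2/t}\le\int_\R e^{-tq^2}dq$. Since $(\lambda^2+q^2)^{-3/2}$ is a positive mixture of such Gaussians, its sum is at most its integral, which is $2/\lambda^2$.
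\end{proof}

\subsection{Choice of the vortex}
The rotations that produce a bubble move have gradient of order $1/|x-p|$ around its centre $p$. So we need Lemma \ref{lem:rot} with the weight $w_p(x)=1/|x-p|$. Closeness in $L^2$ does not control the weighted norm, because $\|w_p\|^2\asymp\log N$. We recover it by translating and rotating the profile slightly. This is the only place where \eqref{H2} is used.

Fix a $1/N$-net of $SO(3)$ with at most $CN^3$ elements. For a map $m$, a point $x_0$, a plaquette centre $p$ and $P\in SO(3)$, write $m_{p,P}=P\,m(\cdot-p+x_0)$.

\begin{lemma}\label{lem:hardy}
Assume \eqref{H2}. Let $m$ be smooth, $x_0\in\T^2$ and $M,\delta>0$. There is $\delta'>0$ such that the following holds for large $N$. For every $u\in\B_{\delta'}(m)$ outside a set of $\nu$-measure at most $e^{-M/\theta}$, there are a plaquette centre $p$ and an element $P$ of the net with
\[
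|p-x_0|+|P-I|+\|w_p(u-m_{p,P})\|\le\delta .
\]
\end{lemma}

\begin{proof}
Put $\xi=u-m$ and
\[
[\xi]^2=\eps^4\sum_{x\ne z}\frac{|\xi_x-\xi_z|^2}{|x-z|^2}.
\]
The terms with $|x-z|>\ell$ contribute at most $C\ell^{-2}\|\xi\|^2$. The others contribute at most
\[
C\ell^2+C\sum_{k\neq0}\min(\ell^2\omega_k,\log N)\,|\hat u_k|^2 .
\]
The last sum is $\|\cT\nabla u\|^2$ with $\|\cT\|^2\le\ell^2$ and $\|\cT\|_{\rm HS}^2\le C\log^2N$. Given $\eta>0$, choose first $\ell$ and then $\delta'$ small. By Corollary \ref{cor:GD}(a),(c) and \eqref{H2}, we have $\|\xi\|^2+[\xi]^2\le\eta$ on $\B_{\delta'}(m)$, outside a set of $\nu$-measure $e^{-M/\theta}$.

For such $u$ and a small $\delta_1>0$, averaging gives a site $z\in B_{\delta_1}(x_0)$ with
\[
|\xi_z|^2+\eps^2\sum_{x\ne z}\frac{|\xi_x-\xi_z|^2}{|x-z|^2}\le C\eta/\delta_1^2 .
\]
Let $p$ be the centre of a plaquette at $z$. Choose $P\in SO(3)$ with $m_{p,P}(z)=u_z$ and $|P-I|\le C(|\xi_z|+\delta_1)$. The function $g=m-m_{p,P}$ has Lipschitz constant at most $C(|\xi_z|+\delta_1)$, and
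\[
u_x-m_{p,P}(x)=(\xi_x-\xi_z)+(g(x)-g(z)).
\]
Hence $\|w_p(u-m_{p,P})\|\le C(\sqrt\eta/\delta_1+\delta_1)$. Moving $P$ to the net adds $O(N^{-1}\sqrt{\log N})$. Now take $\delta_1$, and then $\eta$, small.
\end{proof}

\subsection{Transport along a chain}

\begin{proposition}\label{prop:transport}
Consider a smooth chain from $m$ to $m'$ of cost at most $\bar c$. If it contains a bubble move, assume \eqref{H2}. For $M,\eta>0$ there are $\delta,C>0$ such that the following holds for large $N$.

Let $B\subset\B_\delta(m)$ be a Borel set with $\nu(B)\ge e^{-M/\theta}$. Then there are a set $G\subset B$ with $\nu(G)\ge e^{-\eta/\theta}\nu(B)$ and rotation fields $R_s$, $0\le s\le1$, with $R_0=I$ and $|\partial_sR_s|\le CN$, such that for all $u\in G$ and all $s$,
\begin{gather}
\cE_N(R_su)-\cE_N(u)\le\bar c-\cE(m)+\eta,\label{T1}\\
|\cE_N(R_1u)-\cE_N(u)-\cE(m')+\cE(m)|\le\eta,\qquad\|R_1u-m'\|\le\eta .\label{T2}
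\end{gather}
\end{proposition}

\begin{proof}
\emph{Deformations.} For a smooth homotopy $(m_s)$, solve $\partial_sR_s=(m_s\times\partial_sm_s)\times R_s$ with $R_0=I$. Then $R_sm_0=m_s$, and \eqref{rothyp} holds with $w=1$. Also $\cE_N(m_s)\to\cE(m_s)$ uniformly. Obtain $G$ from $B$ by removing the exceptional set of Lemma \ref{lem:rot}, applied with $M+1$ and $\eta/2$.

\emph{Bubble moves.} Let the move be $(m^\lambda)_{0\le\lambda\le\lambda_0}$, centred at $x_0$ and run in either direction. We consider the lattice paths $m^\lambda_{p,P}$ with $|p-x_0|+|P-I|\le\delta_1$.

First we check \eqref{rothyp} with $w=w_p$. The map $\Sigma(\lambda\chi/z)$ is the image of $e_3$ under the rotation by the angle $2\arctan(\lambda\chi/|z|)$ about a horizontal axis that depends only on $z/|z|$. Conjugate this rotation by $PO$, centre it at $p$, and extend it by the identity. We get fields $\hat R_\lambda$ with $\hat R_\lambda m^0_{p,P}=m^\lambda_{p,P}$ and
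\[
|\nabla\hat R_\lambda|+|\partial_\lambda\hat R_\lambda|\le C/|x-p|.
\]
We take $R_s=\hat R_{s\lambda_0}$ for the forward move, and $R_s=\hat R_{(1-s)\lambda_0}\hat R_{\lambda_0}^{-1}$ for the backward move. All bonds stay at distance at least $\eps/2$ from $p$. Moreover, in the disc,
\[
|\nabla^jm^\lambda_{p,P}|\le C\lambda(\lambda+|x-p|)^{-j-1},\qquad j=1,2.
\]
This gives \eqref{rothyp}, with $K$ independent of $N$, $p$ and $P$.

Next we bound the energy of the profiles. By Lemma \ref{lem:BP}, the bonds in the region where $\chi=1$ carry energy at most $4\pi$. The other bonds meeting the disc carry $O(\lambda^2)$. Also $\|m^\lambda_{p,P}-m^0_{p,P}\|^2\le C\lambda$ on the lattice. So \eqref{Jbil} gives, uniformly in $N$,
\[
\cE_N(m^\lambda_{p,P})\le\cE_N(m^0_{p,P})+4\pi+C\sqrt\lambda .
\]
For $\lambda=0$, and uniformly for $\lambda$ bounded away from $0$, we have $\cE_N(m^\lambda_{p,P})=\cE(m^\lambda)+O(\delta_1)+o(1)$. Recall that $\bar c\ge\cE(m^0)+4\pi$. Hence, for small $\delta_1$ and large $N$, the whole lattice path has energy at most $\bar c+\eta/4$. At its two ends, the energies and the profiles are within $\eta/4$ of those of $m$ and $m'$.

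Decrease $\delta_1\le\eta/4$ so that it can serve as $\delta$ in Lemma \ref{lem:rot}, with $M+1$ and $\eta/4$. Apply Lemma \ref{lem:hardy} to the initial map of the move, with $M+1$ and $\delta_1$; this determines $\delta$. There are at most $CN^5$ pairs $(p,P)$. Remove from $B$ the exceptional set of Lemma \ref{lem:hardy}, and those of Lemma \ref{lem:rot} for all pairs. At least half of $\nu(B)$ remains. One pair then serves a subset $G$ with $\nu(G)\ge cN^{-5}\nu(B)$, and on $G$ both \eqref{T1} and \eqref{T2} hold.

\emph{Concatenation.} Suppose the statement holds for chains from $m$ to $m''$ and from $m''$ to $m'$, and let $\eta\le1$. Apply it to the second chain with $M+|\cE(m'')-\cE(m)|+2$ and $\eta/4$, obtaining $\delta''$. Apply it to the first with $M$ and $\min(\eta/4,\delta'')$, obtaining $G$ and $R_s$.

The map $R_1$ preserves $\sigma$. By \eqref{T2}, it multiplies the $\nu$-measure of each subset of $G$ by $e^{(\cE(m)-\cE(m''))/\theta}$, up to a factor between $e^{-\eta/4\theta}$ and $e^{\eta/4\theta}$. So the second statement applies to $R_1G$, and yields $G'\subset R_1G$. The set $R_1^{-1}G'$ and the composed path have the required properties.
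\end{proof}

\section{Proof of the equilibrium large deviations}\label{sec:ldp}

In view of Proposition \ref{prop:upper}, \eqref{replace} and the density of smooth maps, Theorem \ref{thm:ldp} follows once we show that
\begin{equation}\label{lower}
\liminf_N\theta\log\pi^0(\B_r(m))\ge-E(m)\qquad\text{for smooth $m$ and all $r>0$.}
\end{equation}
In this section we may therefore take $\cE=E$ and $\nu=\pi^0$.

By Proposition \ref{prop:upper}, $\pi^0$ concentrates near the constant maps. By rotation invariance, $\liminf\pi^0(\B_\delta(e_3))>0$ for every $\delta>0$. Proposition \ref{prop:transport}, applied to $B=\B_\delta(e_3)$, gives \eqref{lower} for all null-homotopic $m$. Under \eqref{H2} it gives \eqref{lower} for every $m$.

To reach all degrees under \eqref{H1}, we avoid the vortex. We fold $m$ to a null-homotopic map of almost the same energy, and unfold it by reflecting clusters. That cluster reflections change the topological charge was exploited numerically in \cite{BPW}.

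\subsection{Cluster reflections}
We use the coupling of \cite{ES,Wolff}. Given $u$, declare the bonds open independently, with probabilities $1-\exp(-2(u_x^3u_y^3)_+/\theta)$. Let $\hat\pi$ be the joint law when $u$ has law $\pi^0$. The sign of $u^3$ is constant on each open cluster. Given $(u^1,u^2,|u^3|)$ and the open bonds, these signs are independent and uniform. So reflecting $u^3\mapsto-u^3$ on a union of clusters, selected as a function of the open bonds, preserves $\hat\pi$.

\begin{lemma}\label{lem:cluster}
Let $\tilde m$ be smooth, and let $|\tilde m^3|\ge c_0>0$ on a small disc $B_{8\rho}(x)$. Let $\mathcal X$ be the event that some cluster meets $B_\rho(x)$, leaves $B_{8\rho}(x)$, and has the sign opposite to that of $\tilde m^3(x)$. Then
\[
\lim_{\eta\to0}\limsup_N\theta\log\hat\pi\big(\mathcal X,\ u\in\B_\eta(\tilde m)\big)=-\infty .
\]
\end{lemma}

\begin{proof}
Fix $M\ge1$ and $0<\ell\le\rho/100$. Let $\mathcal I$ be the event that $B_{4\rho}(x)$ contains a dual path of diameter at least $\ell$ that crosses only closed bonds.

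\emph{Step 1: $\hat\pi(\mathcal I,\ u\in\B_\eta(\tilde m))\le CN^4e^{-M/\theta}$ for small $\eta$ and large $N$.} It suffices to treat paths with fixed endpoints $a,a'$ satisfying $|a-a'|\ge\ell$. Fix a dual path from $a$ to $a'$ in the disc. Put $s_b=-1$ on the bonds it crosses, $s_b=1$ elsewhere, and $Q_b=\operatorname{diag}(1,1,s_b)$.

Let $\varsigma_x$ be the sign of $u^3_x$, and $\beta=|u^3_xu^3_y|/\theta$. Expand the weights of $\pi^0$ and $\pi^Q$ using
\[
e^{\beta s_b\varsigma_x\varsigma_y}=e^{-\beta}\big(1+(e^{2\beta}-1)\mathbf 1_{\{s_b\varsigma_x\varsigma_y=1\}}\big),
\]
and sum over the signs. The two resulting weights of $(u^1,u^2,|u^3|)$ and the open bonds agree whenever $\prod s_b=1$ along every open cycle. This is the case if a closed dual path joins $a$ to $a'$ in the disc, because it is homologous to the fixed path. Hence it suffices to bound the $\pi^Q$-measure of
\[
\mathcal A=\big\{\big\||u^3|-|\tilde m^3|\big\|\le\eta\big\}.
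\]

For scalar fields put $\nabla^s_bv=(v_y-s_bv_x)/\eps$ and $\Delta^s=-(\nabla^s)^*\nabla^s$. Let $v=(1-t\Delta^s)^{-1}u^3$ with $0<t\le1$. The random walk expansion of the resolvent gives
\[
\operatorname{tr}(1-t\Delta^s)^{-1}\le\operatorname{tr}(1-t\Delta)^{-1}\le Ct^{-1}\log N .
\]
Thus $u^3-v$ and $\nabla^sv$ are the images of $\nabla^su^3$ under maps with squared norms at most $t$ and $1$. Their squared Hilbert-Schmidt norms are at most $Ct^{-1}\log N$. By Corollary \ref{cor:GD}(a), outside a set of $\pi^Q$-measure $e^{-M/\theta}$,
\begin{equation}\label{twist}
\|u^3-v\|^2\le5tM,\qquad\|\nabla^sv\|^2\le5M .
\end{equation}

Consider the square lattice circuits around $a$ with half-sides between $\ell/4$ and $\ell/2$. Along each of them $\prod s_b=-1$. So each contains a bond with $s_bv_xv_y\le0$, and there $|v_x|\le\eps|\nabla_b^sv|$. By \eqref{twist}, at least half of the circuits satisfy $\eps\sum|\nabla^s_bv|^2\le CM/\ell$. On these, the Cauchy-Schwarz inequality shows that $|v|\le c_0/2$ along an arc of length at least $c\ell c_0^2/M$. Consequently
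\[
\|(c_0-|v|)_+\|_{L^2(B_{8\rho}(x))}\ge c(c_0,\ell,M)>0 .
\]
On $\mathcal A$, the left side is at most $\eta+\sqrt{5tM}$. For small $t$ and $\eta$ this is a contradiction. Hence $\pi^Q(\mathcal A)\le e^{-M/\theta}$.

\emph{Step 2.} Outside $\mathcal I$, planar duality gives a long-way open crossing of every $2\ell\times6\ell$ rectangle in $B_{4\rho}(x)$. These crossings form a connected network, which meets every path of diameter at least $20\ell$ that starts in $B_{2\rho}(x)$. So at most one cluster of such a diameter meets $B_{2\rho}(x)$.

On $\mathcal X\setminus\mathcal I$ this cluster has the wrong sign. All sites of the right sign in $B_\rho(x)$ then belong to clusters of diameter less than $20\ell$. Reflect all clusters of diameter less than $20\ell$ that meet $B_\rho(x)$. If $u\in\B_\eta(\tilde m)$, the sites of the wrong sign have area at most $C\eta^2/c_0^2$. So the new third component is within $C\eta/c_0$ of $-\tilde m^3$ in $L^2(B_\rho(x))$, and within $\eta$ of $\tilde m^3$ outside $B_{\rho+21\ell}(x)$.

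A map whose third component takes exactly these values has energy at least $c\,c_0^2\rho/\ell$. By Proposition \ref{prop:upper} and the compactness of sublevel sets,
\[
\lim_{\eta\to0}\limsup_N\theta\log\hat\pi\big(\mathcal X\setminus\mathcal I,\ u\in\B_\eta(\tilde m)\big)\le-c\,c_0^2\rho/\ell .
\]
Since $M$ and $1/\ell$ are arbitrarily large, the lemma follows.
\end{proof}

\subsection{Unfolding}
We now prove \eqref{lower}. For small $\delta>0$, let $\tilde m$ be the normalisation of
\[
\big(m^1,\ m^2,\ \sqrt{(m^3)^2+\delta^2}-2\delta\big).
\]
It omits $-e_3$, so it is null-homotopic. It is uniformly within $C\delta$ of $(m^1,m^2,|m^3|)$, and $E(\tilde m)\le(1-2\delta)^{-2}E(m)$. Moreover $\tilde m^3<0$ on $\{m^3=0\}$, and $\tilde m^3>0$ on $\Omega_\pm=\{\pm m^3\ge2\delta\}$.

Cover $\{m^3=0\}$ and $\Omega_+$ by finitely many discs $B_\rho(x)$ to which Lemma \ref{lem:cluster} applies. A cluster that meets both $\Omega_-$ and $\Omega_+$ meets a disc with $\tilde m^3<0$ and a disc with $\tilde m^3>0$. It therefore causes the event $\mathcal X$ for one of them. We already know \eqref{lower} for $\tilde m$. So, for small $\eta$, Lemma \ref{lem:cluster} gives
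\[
\liminf_N\theta\log\hat\pi\big(u\in\B_\eta(\tilde m),\ \text{no cluster meets both $\Omega_-$ and $\Omega_+$}\big)\ge-E(\tilde m).
\]
On this event, reflect all clusters that meet $\Omega_-$. The result lies within $C(\eta+\delta)$ of $m$, and the reflection preserves $\hat\pi$. Letting $\eta$ and $\delta$ tend to zero proves \eqref{lower}, and hence Theorem \ref{thm:ldp}. \qed

\section{Proof of the N\'eel-Brown law}\label{sec:NB}

Write $\cE_*=\cE(m_*)$. By Theorem \ref{thm:ldp} and its proof, $\theta\log\nu(\cM)\to-\min\cE$. So the initial law satisfies
\begin{equation}\label{init}
\mu_N\le e^{(\cE_*+o(1))/\theta}\,\nu .
\end{equation}

\subsection{Lower bound}
Let $\cE_*\le c<\Gamma$. In the compact space $X_c$, the component of $m_*$ is the intersection of its open and closed neighbourhoods. One of these, $K_0$, is disjoint from $S$. Choose $\rho>0$ with $\dist(K_0,S\cup(X_c\setminus K_0))\ge4\rho$. The closed shell
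\[
F=\{\rho\le\dist(\cdot,K_0)\le3\rho\}
\]
does not meet $X_c$. By Proposition \ref{prop:upper}, $\nu(F)\le e^{-(c-o(1))/\theta}$.

In It\^o form, each spin in \eqref{sllg} has drift at most $CN^2$, and its quadratic variation grows at rate at most $C\theta N^2$. From any starting point, the probability of moving by more than $\rho$ within time $N^{-6}$ is thus at most $CN^2e^{-c_1N^4/\theta}$, with $c_1=c_1(\rho)>0$.

Let $r<\rho$, and suppose $\|u(0)-m_*\|<\rho$ and $\tau_r(S)\le t$. Then $\dist(u,K_0)$ takes the value $2\rho$ before time $t$. So either such a fast move occurs in one of the intervals $[jN^{-6},(j+1)N^{-6}]$, or $u(jN^{-6})\in F$, for some $j\le tN^6$. By \eqref{init} and the invariance of $\nu$,
\[
\P(\tau_r(S)\le t)\le o(1)+(1+tN^6)\,e^{(\cE_*-c+o(1))/\theta}.
\]
Taking $c>\Gamma-\delta/2$ proves Theorem \ref{thm:main}(a).

\subsection{Upper bound}
We use the path method for Dirichlet forms, as in \cite{HKS}, with the paths of Proposition \ref{prop:transport}. Fix $r,\delta>0$, and let $0<\eta\le\min(\delta/10,r/4)$. Put $t=e^{(\Gamma-\cE_*+\delta)/\theta}$ and $U=\{\dist(\cdot,S)>r\}$. By the assumption on $S$ we have $\cE\ge\cE_*$ on $\overline U$. Hence $\nu(U)\le e^{-(\cE_*-\eta)/\theta}$ for large $N$.

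Let $k:\cM\to[0,1]$ be smooth, equal to $0$ on $U$ and to $1$ where $\dist(\cdot,S)\le r/2$. Define
\[
f_s(u)=\mathbb E_u\Big[\mathbf 1_U(u(s))\exp\Big(-\int_0^sk(u(s'))\,ds'\Big)\Big].
\]
Then $f_s(u)\ge\P_u(\tau_r(S)>s)$. For $s>0$ the function $f_s$ is smooth and solves $\partial_sf=Lf-kf$. By \eqref{dirichlet} and the resulting $L^2(\nu)$ energy identity, there is $s_0\in(0,t)$ such that $f=f_{s_0}$ satisfies
\begin{equation}\label{smallform}
\alpha\theta\int\|\grad f\|^2d\nu+\int kf^2d\nu\le\frac{\nu(U)}t\le e^{-(\Gamma+\delta-\eta)/\theta}.
\end{equation}

By Theorem \ref{thm:chain}, mollification and Lemma \ref{lem:smooth}, a smooth chain of cost at most $\Gamma+\eta$ joins $m_*$ to a map $m'$ within $r/4$ of $S$. If $\Gamma<\min\cE+4\pi$ and $\eta$ is small, it contains no bubble move. So Proposition \ref{prop:transport} applies in both cases of (b). Use it with $M=|\cE_*|+\delta$, and call the resulting radius $\delta_0$. Fix $\gamma>0$, and let
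\[
B=\{f\ge\gamma\}\cap\B_{\delta_0}(m_*).
\]
We claim that, for large $N$,
\begin{equation}\label{claim}
\nu(B)\le e^{-(\cE_*+\delta/2)/\theta}.
\end{equation}
We may assume $\nu(B)\ge e^{-M/\theta}$, and take $G$ and $R_s$ from the proposition. For $u\in G$ we have $k(R_1u)=1$ by \eqref{T2}. Integrating along the path,
\[
\gamma^2\le f(u)^2\le2(kf^2)(R_1u)+CN^2\int_0^1\|\grad f\|^2(R_su)\,ds .
\]
Since $R_s$ preserves $\sigma$, \eqref{T1} gives, for every $g\ge0$,
\[
\int_Gg(R_su)\,d\nu\le e^{(\Gamma-\cE_*+2\eta)/\theta}\int g\,d\nu .
\]
Together with \eqref{smallform}, this yields
\[
\gamma^2\nu(G)\le CN^2\theta^{-1}e^{-(\cE_*+\delta-3\eta)/\theta}.
\]
As $\nu(B)\le e^{\eta/\theta}\nu(G)$, the claim \eqref{claim} follows.

By \eqref{init} and \eqref{claim}, $\mu_N(B)\to0$. Therefore
\[
\P(\tau_r(S)>t)\le\int f\,d\mu_N\le\gamma+\mu_N(B)+\mu_N(\|u-m_*\|>\delta_0)=\gamma+o(1).
\]
Since $\gamma$ is arbitrary, Theorem \ref{thm:main}(b) is proved. \qed

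\subsection{Skyrmions}
We prove Theorem \ref{thm:sky}. The energy \eqref{chiral} has the form required, with $A_i=-\kappa e_i$. Since $h(1-m^3)=\frac h2|m-e_3|^2$ and
\[
\Big|\int m\cdot\curl m\Big|=\Big|\int(m-e_3)\cdot\curl m\Big|\le\|m-e_3\|\|\nabla m\|,
\]
we have $\cE(m)\ge c\|m-e_3\|_{H^1}^2$. Every bubble move thus costs at least $4\pi$. Deformations preserve the degree. So Proposition \ref{prop:local} shows that \emph{the degree is locally constant on $X_c$ for every $c<4\pi$}.

\emph{The skyrmion.} We use the trial maps of \cite{Melcher}. In polar coordinates $(\varrho,\varphi)$, consider the bubble move from $e_3$ given by
\[
m^\lambda=\operatorname{sign}(\kappa)\sin\beta\,e_\varphi+\cos\beta\,e_3,\qquad\beta=2\arctan(\lambda\chi(\varrho/\rho)/\varrho).
\]
For small $\lambda$, an integration by parts gives
\[
D(m^\lambda)=-2\pi|\kappa|\int_0^\rho(\beta-\sin\beta\cos\beta)\,d\varrho\le-\pi^2|\kappa|\lambda,
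\]
because the integrand is nonnegative, and at least $\pi/2$ for $\varrho\le\lambda$. The other terms of $\cE$ add up to $4\pi+O(\lambda^2|\log\lambda|)$. Hence $\cE(m^\lambda)<4\pi$ for all small $\lambda>0$, and these maps belong to $\cC$.

For $c<4\pi$ close to $4\pi$, the set $\cC\cap X_c\cap\{\deg\ne0\}$ is therefore compact and nonempty. So $m_*$ exists, and $0<\cE_*<4\pi$. By Proposition \ref{prop:local}, all maps in $X_{\cE_*}$ near $m_*$ lie in $\cC$ and have the same degree as $m_*$. Thus $m_*$ is a local minimiser.

Its Euler-Lagrange equation has the form $-\Delta m=\Omega\cdot\nabla m+g$, with antisymmetric $\Omega\in L^2$ and $g\in L^2$. By \cite{ST}, solutions lie in $W^{2,p}$ for all $p<2$, and bootstrapping shows that $m_*$ is smooth. Finally, $m_*$ is joined to $e_3$ by chains of cost at most $4\pi+\eta$. Their bubble moves have backgrounds of energy at most $\eta$, which have degree zero when $\eta$ is small. Hence $\deg m_*=\pm1$.

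\emph{Nucleation.} The sets $S_0$ and $S_1$ are compact. We have $\Gamma(e_3,S_1)\ge4\pi$ because the degree is locally constant below $4\pi$. We have $\Gamma(e_3,S_1)\le4\pi$ because $m_*\in\cC$. No map has energy below $\cE(e_3)=0$, so Theorem \ref{thm:main} gives (a).

\emph{Lifetime.} Put $S'=X_{\cE_*}\setminus\cC$, which is closed by Proposition \ref{prop:local}, and $S=S_0\cup S'$. By the choice of $m_*$, the set $S$ contains every map of energy less than $\cE_*$. For $c<4\pi$, the component of $m_*$ in $X_c$ lies in $\cC\cap\{\deg\ne0\}$, and so misses $S$. Since $e_3\in S\cap\cC$, we get $\Gamma(m_*,S)=4\pi$. Theorem \ref{thm:main} gives (b) with $S$ in place of $S_0$.

If $S'$ is empty, we are done. Otherwise, note that the components of $m_*$ in $X_c$ are compact and decrease to $\cC$ as $c\downarrow4\pi$. One of them misses $S'$, so $\Gamma(m_*,S')>4\pi$. By Theorem \ref{thm:main}(a), for small $r$ we have $\tau_r(S')>\tau_r(S)$ with probability tending to one. On this event $\tau_r(S_0)=\tau_r(S)$, which proves (b). \qed

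\section{Concluding remarks}\label{sec:end}

The threshold $4\pi$ for energy concentration in \cite{GJM} reappears here as an activation energy. The path that achieves it in Theorem \ref{thm:sky}(a) is a reverse bubbling, which the class of Struwe solutions does not admit. The exponents depend neither on $\alpha$ nor on the lattice energy of a singular core. By Lemma \ref{lem:BP} the core adds no barrier, and by Proposition \ref{prop:upper} it offers no shortcut.

Three questions remain open. First, we have not proved Theorem \ref{thm:main}(b) for topological transitions when \eqref{H1} holds but \eqref{H2} fails. Our vortex twists all short spin waves around it, at an energy cost of order $\theta\log^2N$. Cluster reflections avoid this cost at equilibrium, but they are not continuous paths. Second, we have not shown that $m_*$ in Theorem \ref{thm:sky} minimises $\cE$ among \emph{all} maps of nonzero degree. If there is a lower skyrmion outside $\cC$, its barrier level exceeds $4\pi$, and Theorems \ref{thm:main} and \ref{thm:chain} govern its transitions. Third, our estimates are on the exponential scale and do not give the prefactor predicted in \cite{BMS}.

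\end{document}
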